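\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\renewcommand{\L}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\sH}{\mathscr H}
\newcommand{\sK}{\mathscr K}
\newcommand{\sL}{\mathscr L}
\newcommand{\sN}{\mathscr N}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\sU}{\mathscr U}
\newcommand{\sY}{\mathscr Y}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\X}{\mathcal X}
\newcommand{\vt}{\mathbin{\overline\otimes}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\St}{St}
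\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\id}{id}

\title{Self-embeddings, subfactors and crossed product decompositions\\ of generic property (T) group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve de la Harpe's Jones index problem for a Baire generic group $G$ in the closure of the ICC hyperbolic groups. Such a group is an infinite simple torsion group with property (T). We prove that every embedding of $\L(G)$ into one of its amplifications, of finite index or not, is an amplification of the identity. Hence every finite index subfactor of $\L(G)$ is the commutant of a matrix algebra, and the Jones index set consists of the perfect squares. We also prove that $\L(G)$ is not a crossed product of an infinite dimensional algebra by an infinite group. In particular, two integrality conjectures of Chifan, Ioana, Osin and Sun hold generically, although one of them is false in general. The proof combines local rigidity with small cancellation theory: a non-standard embedding cannot persist on an open set of marked groups.
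\end{abstract}

\section{Introduction}

For a II$_1$ factor $\M$, let $\mathscr I(\M)$ be the set of finite indices $[\M:\N]$ of subfactors $\N\subseteq\M$. Jones \cite{Jo83} showed that this set lies in $\{4\cos^2(\pi/n)\mid n\geq3\}\cup[4,\infty)$, with equality for the hyperfinite factor. Matrix subalgebras always contribute the squares $\mathbb N^2=\{n^2\mid n\in\mathbb N\}$, and Vaes \cite{Va09} built factors with no other finite index subfactors.

Property (T) forces $\mathscr I(\M)$ to be countable \cite{Po86}, and de la Harpe \cite[Problem 5]{dlH95} asked for its values when $\M=\L(G)$ and $G$ is an ICC property (T) group. Chifan, Ioana, Osin and Sun \cite{CIOS26} conjectured that $\mathscr I(\L(G))\subseteq\mathbb N$ for all such $G$. They also made the stronger conjecture that the one-sided fundamental semigroup
$$\mathcal F_s(\L(G))=\{t>0\mid \L(G)\text{ embeds unitally into }\L(G)^t\}$$
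equals $\mathbb N$. Both statements were proved for certain wreath-like products in \cite{CIOS26}, and for certain relatively hyperbolic groups in \cite{AMACK25}. Chifan and Lim \cite{CL25} found wreath-like products with $\mathscr I(\L(G))=\mathbb N$, and asked whether a property (T) group factor can have only the trivial finite index subfactors. The recent preprint \cite{OAI26} describes the finite index bimodules for property (T) lattices in characteristic zero.

There are also negative results. The conjecture on $\mathcal F_s$ was disproved in \cite{CDI26}. Twisted group factors with property (T) can have non-trivial fundamental group \cite{Su26}. The counterexamples to Connes' rigidity conjecture (see \cite{Zh26}) show that isomorphisms of property (T) group factors need not come from the groups.

The positive results above all use special structure: a Bernoulli-type normal subgroup, a product parabolic subgroup, or an ambient algebraic group. It is thus natural to ask which behavior is typical. We answer this question in the sense of Baire category.

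\subsection{Main results}

Fix $m\geq2$. Let $\mathcal H_m$ be the set of ICC hyperbolic groups marked by $m$ generators, and let $\X_m$ be its closure in the compact space of marked groups. The study of generic groups in such spaces goes back to Champetier \cite{Ch00}; see also \cite{Os21}.

\begin{main}\label{A}
There is a comeager set $\mathcal Y\subseteq\X_m$ of infinite simple torsion groups with property (T) such that the following holds for every $G\in\mathcal Y$. If $t>0$ and $\Theta:\L(G)\to\L(G)^t$ is a unital $*$-homomorphism, then $t\in\mathbb N$ and there is a unitary $W\in\L(G)\otimes\mathbb M_t(\mathbb C)$ with
$$\Theta(x)=W(x\otimes1)W^*\quad\text{for all }x\in\L(G).$$
In particular, $\mathcal F_s(\L(G))=\mathbb N$ and every unital endomorphism of $\L(G)$ is an inner automorphism.
\end{main}

No assumption is made on the index or on the relative commutant of the image. Applied to basic constructions, Theorem \ref{A} gives the following.

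\begin{main}\label{B}
Let $G\in\mathcal Y$ and let $\N\subseteq\L(G)$ be a subfactor of finite index. Then $\N'\cap\L(G)\cong\mathbb M_n(\mathbb C)$ for some $n$, and $\L(G)=\N\otimes(\N'\cap\L(G))$. Consequently, $\mathscr I(\L(G))=\mathbb N^2$.
\end{main}

So the situation asked for in \cite{CL25} is the generic one. Our method also reaches the infinite index inclusions that come from group actions.

\begin{main}\label{C}
Let $G\in\mathcal Y$. If $\L(G)\cong\mathcal B\rtimes D$ for a trace preserving action of a countable group $D$ on a tracial von Neumann algebra $\mathcal B$, then $D$ is finite or $\mathcal B$ is finite dimensional.
\end{main}

Factors without non-trivial crossed product decompositions were constructed in \cite{FIT26}. Theorem \ref{C} shows that a generic group factor in $\X_m$ is of this kind. The quotients of a group in $\mathcal H_m$ form an open subset of $\X_m$. Hence every non-elementary hyperbolic group has quotients satisfying all three theorems.

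All three results follow from a classification of embeddings of $\L(G)$ into amplifications of $\L(G\times G^k)$, given in Theorem \ref{classification}. We do not apply deformation/rigidity arguments to $G$ itself. By property (T), the groups admitting a non-standard embedding with a given finite approximation form a closed set, and the embedding is locally unique. If this set had interior, we could follow the embedding through small cancellation quotients. We use quotients in which a chosen subgroup $K$ acquires an infinite centralizer. This forces the embedding to preserve $\L(K)$, and the conclusion survives in the limit, where the centralizer has disappeared. Doing this for subgroups containing $a$, $b$ and $ab$ makes the embedding standard.

Local rigidity under property (T) goes back to Connes \cite{Co80} and Popa \cite{Po86}; its use in separability arguments appears in \cite{Oz04,Po07}. Our intertwining arguments follow \cite{Po06,IPP08}, and our use of Dehn filling follows \cite{CIK15,CDK23}. Theorem \ref{C} uses the dual coaction as in \cite{PV10,IPV13}. The new part is the persistence argument of Section \ref{sec:emb}.

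We do not settle the conjecture $\mathscr I(\L(G))\subseteq\mathbb N$ for all ICC property (T) groups. In particular, we do not prove it for the hyperbolic groups themselves, which form a countable dense subset of $\X_m$.

\section{Preliminaries}

\subsection{Marked groups and relative hyperbolicity}

Let $S$ be a set with $m$ elements. A marked group is a quotient of the free group on $S$. We have $G_n\to G$ if each word is trivial in $G$ exactly when it is trivial in $G_n$ for all large $n$. The quotients of a finitely presented group form a clopen set. All groups in $\X_m$ are infinite.

Call a pair $(G,K)$ \emph{admissible} if $G$ is a finitely generated ICC group which is hyperbolic relative to the proper subgroup $K$. We allow $K=\{1\}$. For a loxodromic element $h$, let $E(h)$ be the maximal elementary subgroup containing it. A subgroup is \emph{suitable} if it contains non-commensurable loxodromic elements $f,h$ with $E(f)\cap E(h)=\{1\}$. Equivalently, it is non-elementary, contains a loxodromic element, and normalizes no non-trivial finite subgroup \cite{AMO07}. We use the following facts.

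\begin{enumerate}
\item[(R1)] Peripheral subgroups are finitely generated and form an almost malnormal family. A peripheral subgroup may be deleted if it is hyperbolic, and may be replaced by subgroups relative to which it is hyperbolic \cite{Os06a,DS05}.
\item[(R2)] If $(G,K)$ is admissible and $h$ is loxodromic, then $G$ is hyperbolic relative to $\{K,E(h)\}$ \cite{Os06b}. There are non-commensurable loxodromic elements with $E(h)=\la h\ra$. A non-elementary relatively hyperbolic group with no non-trivial finite normal subgroup is ICC \cite{AMO07}.
\item[(R3)] Let $G$ be finitely generated and hyperbolic relative to $K$, let $D\leq G$ be suitable, and let $F\subseteq G$ be finite. There is an epimorphism $\eta:G\to\bar G$, injective on $K\cup F$, such that $\eta(D)=\bar G$ and $(\bar G,\eta(K))$ is admissible \cite[Theorem 2.4 and Lemma 5.1]{Os10}.
\item[(R4)] Let $G$ be hyperbolic relative to $\{K_i\}$ and let $F\subseteq G$ be finite. Suppose the normal subgroups $N_i\lhd K_i$ avoid a sufficiently large finite set of non-trivial elements, and let $T$ be their normal closure. Then the $K_i/N_i$ embed in $G/T$, the group $G/T$ is hyperbolic relative to them, and $F$ injects into $G/T$ \cite[Theorem 1.1]{Os07}. Moreover, $T$ is a free product of conjugates of the $N_i$ \cite[Theorem 7.19]{DGO17}.
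\end{enumerate}

\begin{lem}\label{enlarge}
Let $(G,K)$ be admissible and let $Q\geq K$ be finitely generated. There are epimorphisms $\eta_n:G\to G_n$ with $G_n\to G$, and copies of $Q$ in $G_n$, such that $(G_n,Q)$ is admissible and $\eta_n|_K$ is the inclusion $K\subseteq Q$. For each $x\in G\setminus K$ we have $\eta_n(x)\notin Q$ for all large $n$.
\end{lem}

\begin{proof}
The group $G*_KQ$ is hyperbolic relative to $Q$ \cite[Theorem 0.1]{Da03}. Every non-zero power of a loxodromic element of $G$ fixes exactly one vertex of the Bass--Serre tree. So loxodromic elements of $G$ stay loxodromic, and their elementary closures and non-commensurability are unchanged. Thus $G$ is suitable in $G*_KQ$. Apply (R3) with $D=G$, taking for $F$ the ball of radius $n$ in $G$.
\end{proof}

\begin{lem}\label{fill}
If $(G,K)$ is admissible and $K$ is residually finite, then $G$ is a limit of ICC hyperbolic quotients in which $K$ has finite image.
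\end{lem}

\begin{proof}
Take a loxodromic $h$ with $E(h)=\la h\ra$. Apply (R4) to $\{K,\la h\ra\}$, using deep finite index normal subgroups of $K$ and the trivial subgroup of $\la h\ra$. The quotients are hyperbolic and converge to $G$, and $\la h\ra$ is almost malnormal in them. A finite normal subgroup commutes with a power of $h$, so it lies in $\la h\ra$ and is trivial. If a quotient were virtually cyclic, it would equal $\la h\ra$ by almost malnormality. This is impossible for deep quotients, as $G$ is not abelian.
\end{proof}

\begin{prop}\label{generic}
A generic group in $\X_m$ is simple, is torsion, and is a quotient of a property (T) group in $\mathcal H_m$.
\end{prop}

\begin{proof}
This is known (compare \cite{Ch00,Os21}), and we recall the argument. Each condition is a countable intersection of open conditions, so it suffices to check that these are dense. Let $G\in\mathcal H_m$ and $1\neq g\in G$. The normal closure of $g$ is suitable, so by (R3) it maps onto quotients arbitrarily close to $G$. If $g$ has infinite order, Lemma \ref{fill} with $K=E(g)$ makes it torsion in nearby quotients. Finally, apply Lemma \ref{enlarge} with $K=\{1\}$ and $Q$ an infinite torsion-free hyperbolic property (T) group. Then $G_n$ is hyperbolic. Being malnormal and torsion-free, $Q$ is suitable for the trivial peripheral structure. By (R3) it maps onto quotients close to $G_n$.
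\end{proof}

The next lemma is proved in the Appendix.

\begin{lem}\label{slots}
Let $(G,P)$ be admissible, with $P$ infinite and $G$ generated by $S$. There are elements $a_s$, $s\in S\cup\{1\}$, which generate $G$, and an element $b\in G$, such that for every $s$:
\begin{enumerate}
\item $\la P,a_s,b\ra=P*\la a_s\ra*\la b\ra\cong P*\mathbb F_2$;
\item the pair $(G,\la P,c\ra)$ is admissible for each $c\in\{b,\,a_s,\,a_sb,\,a_s^{-1}b\}$.
\end{enumerate}
\end{lem}

\subsection{Modules and intertwining}

Let $G,H$ be countable groups, let $\Lambda=G\times H$, and identify $G$ with $G\times\{1\}$. An \emph{$(A,\Lambda)$-module} is a Hilbert space $\sH$ with a normal right action of $\L(\Lambda)$ and a commuting unitary left action of a group $A$. We write $R_x\xi=\xi x$. For $\sZ\subseteq\sH$ and $X\subseteq G$, the closed span of the translates $\sZ x$, $x\in X$, is denoted by $\sZ X$.

For $B\leq G$, let $\End_B(\sH)$ be the commutant of the right action of $B\times H$. Let $\Tr_B$ be its canonical trace, and let $\dim_B$ be the dimension over $\L(B\times H)$. We call $\sH$ \emph{finite} if $\dim_G\sH<\infty$. For $B_0\leq B$ and $T\in\End_{B_0}(\sH)_+$ we have the standard formula
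\begin{equation}\label{transfer}
\Tr_{B_0}(T)=\Tr_B(T^B),\qquad\text{where } T^B=\sum_{x\in B_0\backslash B}R_xTR_x^*.
\end{equation}
Here $T^B$ lies in the extended positive cone of $\End_B(\sH)$.

Suppose $A$ acts unitarily on $\sH$ and commutes with the right action of $B\times H$. Define $\Fin_\sH(A,B)$ to be the closed span of all closed subspaces $\sZ$ which are invariant under $A$ and $B\times H$ and satisfy $\dim_B\sZ<\infty$. It contains the range of every $A$-invariant element of $L^2(\End_B(\sH))$. If $\sH=p\,\ell^2(\Lambda)^d$ and $A$ acts through $\Theta:A\to\sU(p\mathbb M_d(\L(\Lambda))p)$, then $\Fin_\sH(A,B)\neq0$ means that $\Theta(A)''\prec\L(B\times H)$ in Popa's sense \cite{Po06}.

An $(A,\Lambda)$-module is \emph{coarse} if, as a representation of $A\times H$, it embeds in a multiple of the regular representation. In that case $L^2(\End_{\{1\}}(\sH))$ embeds in a multiple of the regular representation of $A$. Hence
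\begin{equation}\label{coarse}
\Fin_\sH(A_0,B)=0\quad\text{whenever $A_0\leq A$ is infinite and $B\leq G$ is finite.}
\end{equation}

The following is a version of the usual control of normalizers \cite{Po06,IPP08}.

\begin{lem}\label{mal}
Let $B\leq G$ be almost malnormal, let $\sH$ be a coarse $(A,\Lambda)$-module, and let $A_0\leq A$ be infinite.
\begin{enumerate}
\item For $x\in G\setminus B$, the spaces $\Fin_\sH(A_0,B)$ and $\Fin_\sH(A_0,B)x$ are orthogonal.
\item Assume $\sH$ is finite. Then $\dim_B\Fin_\sH(A_0,B)<\infty$. If $A_1\leq A$ is infinite and commutes with $A_0$, then $\Fin_\sH(A_0,B)=\Fin_\sH(A_1,B)$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Put $B'=x^{-1}Bx$ and $B_0=B\cap B'$, a finite group. Let $e\in\End_B(\sH)$ and $f\in\End_{B'}(\sH)$ be $A_0$-invariant projections of finite trace. We must show that $fe=0$. By \eqref{transfer}, $f^G$ is an $A_0$-invariant element of $L^1(\End_G(\sH))$. Put $q=1_{[0,c]}(f^G)$. The set $B_0\backslash B$ injects into $B'\backslash G$. So, viewing $qfq$ in $\End_{B_0}(\sH)$, we have $(qfq)^B\leq qf^Gq\leq c$. Therefore
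$$\Tr_{B_0}(eqfqe)=\Tr_B(e(qfq)^Be)\leq c\Tr_B(e)<\infty.$$
The operator $eqfqe$ is $A_0$-invariant, so it vanishes by \eqref{coarse}. Let $c\to\infty$.

2. By part 1 and \eqref{transfer}, $\dim_B\Fin_\sH(A_0,B)\leq\dim_G\sH$. This subspace is $A_1$-invariant, so it lies in $\Fin_\sH(A_1,B)$. The reverse inclusion follows by symmetry.
\end{proof}

From now on $P=P_1\times P_2$, where $P_1=P_2=\mathrm{SL}_3(\mathbb Z)$. This group is residually finite and has property (T).

\begin{prop}\label{locate}
Let $(G,P)$ be admissible, let $H$ be ICC or trivial, and let $\sY$ be a finite coarse $(P,\Lambda)$-module. Put $\sL=\Fin_\sY(P,P)$. Then $\dim_P\sL<\infty$ and
$$\sY=\bigoplus_{x\in P\backslash G}\sL x.$$
\end{prop}

\begin{proof}
By Lemma \ref{mal} the sum is orthogonal and $\dim_P\sL<\infty$. The complement of $\sL G$ is again a finite coarse $(P,\Lambda)$-module. So it suffices to show that $\sL\neq0$ when $\sY\neq0$. Lemma \ref{mal} also gives $\sL=\Fin_\sY(P_1,P)=\Fin_\sY(P_2,P)$.

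By (R4) there is a finite index subgroup $P_0\lhd P$ whose normal closure $T$ is a free product of conjugates of $P_0$, with $G/T$ hyperbolic. Write $\sY=p\,\ell^2(\Lambda)^d$, with left action $\Theta$. We use \cite[Theorem 1.4]{PV14}, applied along $G\to G/T$ as in \cite[Section 3]{CIK15}. It says that an amenable subalgebra of $p\mathbb M_d(\L(\Lambda))p$ either intertwines into $\L(T\times H)$, or has normalizer amenable relative to $\L(T\times H)$.

Suppose every abelian subalgebra of $\Theta(P_1)''$ intertwines into $\L(T\times H)$. Then so does $\Theta(P_1)''$, by \cite[Corollary F.14]{BO08}. Otherwise $\Theta(P_2)''$ is amenable relative to $\L(T\times H)$, and hence intertwines into it by property (T). Thus $\Fin_\sY(P_i,T)\neq0$ for some $i$.

Now $\L(T\times H)$ is the free product, amalgamated over $\L(H)$, of algebras $\L(x^{-1}P_0x\times H)$. A property (T) subalgebra of an amplification of such a free product intertwines into one of the free factors \cite[Theorem 4.3]{IPP08}. So $\Fin_\sY(P_i,x^{-1}P_0x)\neq0$ for some $x$. Translating by $x^{-1}$ and using $[P:P_0]<\infty$, we obtain $\Fin_\sY(P_i,P)\neq0$.
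\end{proof}

\section{Embeddings of II$_1$ factors associated with generic groups}\label{sec:emb}

Fix $k\geq0$ and a property (T) group $\Gamma\in\mathcal H_m$. Choose $\kappa>0$ such that, in every unitary representation of $\Gamma$, each vector $v$ lies within $\kappa^{-1}\max_{s\in S}\|sv-v\|$ of an invariant vector. For a quotient $G$ of $\Gamma$ put $H=G^k$ and $\Lambda=G\times H$. We use $H_n,\Lambda_n$ for the groups attached to $G_n$. Fix a free ultrafilter $\omega$ on $\mathbb N$.

\subsection{Framed modules and their limits}

\begin{defn}
A \emph{framed module} over $G$ of type $(d,C)$ is a $(G,\Lambda)$-module $\sH$ generated by vectors $\xi_1,\dots,\xi_d$ such that, for all finitely supported families of scalars,
\begin{align}
\Big\|\sum_{j}\sum_{x\in\Lambda}c_{j,x}\,\xi_jx\Big\|^2&\leq\sum|c_{j,x}|^2,\label{F1}\\
\Big\|\sum_{g\in G,\,y\in H}c_{g,y}\,g\xi_jy\Big\|^2&\leq C\sum|c_{g,y}|^2\qquad(1\leq j\leq d).\label{F2}
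\end{align}
By \eqref{F1}, the vectors $\xi_j$ define a $\Lambda$-equivariant contraction $V:\ell^2(\Lambda)^d\to\sH$. We put $\varphi(g)=V^*gV\in\mathbb M_d(\L(\Lambda))$.
\end{defn}

By \eqref{F2}, framed modules are coarse. The operators $U_g\xi=g\xi g^{-1}$, $g\in G$, form a representation commuting with the right action of $H$. We write $\St(\sH)$ for the space $\Fin_\sH(G,\{1\})$ formed with this representation, and call it the \emph{standard part} of $\sH$.

Let $G_n\to G$, and let $\sH_n$ be framed modules over $G_n$ of a fixed type. Their \emph{limit} $\sH$ is the closed span, in the Hilbert space ultraproduct $\prod_\omega\sH_n$, of the vectors $g\xi_jx$, where $\xi_j=(\xi_{n,j})_n$. Finitely many distinct elements of $G$ lift to distinct elements of $G_n$ for large $n$. So \eqref{F1} and \eqref{F2} pass to the limit, and $\sH$ is a framed module over $G$ of the same type. The Fourier coefficients of $\varphi(g)$ are the limits of those of $\varphi_n(g)$.

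The tracial ultraproduct $\prod_\omega\L(\Lambda_n)$ contains $\L(\Lambda)$. It acts normally on the closure of the space of sequences of uniformly right bounded vectors. This closure contains $\sH$, and the action extends that of $\L(\Lambda)$ on $\sH$.

\begin{lem}\label{lift}
In this setting, let $B\leq G$ and $B_n\leq G_n$ be subgroups such that each element of $B$ lies in $B_n$ for $\omega$-almost all $n$. Let a property (T) group $A$ act unitarily on each $\sH_n$, commuting with $B_n\times H_n$. Assume that the resulting action on the ultraproduct preserves $\sH$. Then
$$\Fin_\sH(A,B)\subseteq\prod\nolimits_\omega\Fin_{\sH_n}(A,B_n).$$
\end{lem}

\begin{proof}
Put $\Sigma=B\times H$ and $\Sigma_n=B_n\times H_n$. Let $\sZ\subseteq\sH$ be invariant under $A$ and $\Sigma$, with $\dim_B\sZ<\infty$. After cutting by central projections of $\L(\Sigma)$, we may assume that $\sZ\cong q\,\ell^2(\Sigma)^l$. Let $\eta=(\eta_1,\dots,\eta_l)$ be the row of vectors corresponding to the columns of $q$. Then $\eta q=\eta$ and $a\eta=\eta\pi(a)$, where $\pi(a)\in\mathbb M_l(\L(\Sigma))$ satisfies $\pi(a)\pi(a)^*=q$.

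Represent $\eta$ by rows $\eta_n$, and $\pi(a)$ by a bounded sequence $\pi_n(a)\in\mathbb M_l(\L(\Sigma_n))$. Along $\omega$,
$$\|a\eta_n-\eta_n\pi_n(a)\|\to0\quad\text{and}\quad\|\eta_n\pi_n(a)\pi_n(a)^*-\eta_n\|\to0.$$
Define $\psi_n(T)=\la T\eta_n,\eta_n\ra$ for $T\in\End_{B_n}(\sH_n)$, summing over the entries of the row. We have
$$\la T\eta_n\pi_n(a),\eta_n\pi_n(a)\ra=\la T\eta_n\pi_n(a)\pi_n(a)^*,\eta_n\ra.$$
Hence $\|\psi_n(a^{-1}\cdot a)-\psi_n\|\to0$ for every $a\in A$.

Write $\psi_n=\Tr_{B_n}(h_n^2\,\cdot)$ with $h_n\geq0$. By the Powers--St\o rmer inequality, the vectors $h_n\in L^2(\End_{B_n}(\sH_n))$ are asymptotically $A$-invariant. By property (T), their distance to the $A$-invariant vectors tends to $0$. Let $f_n$ be the projection onto $\Fin_{\sH_n}(A,B_n)$. Then
$$\|(1-f_n)\eta_n\|=\|(1-f_n)h_n\|_2\to0.$$
So the ultraproduct in the statement contains $\eta_1,\dots,\eta_l$. It is closed and $\Sigma$-invariant, and therefore contains $\sZ$.
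\end{proof}

\subsection{Closed families and local uniqueness}

Let $\delta>0$ be a small number, depending only on $m$ and $\kappa$, to be fixed in Lemma \ref{common}. Consider the following data:
\begin{itemize}
\item integers $d,C,r\geq1$;
\item a clopen set $\mathcal V\subseteq\X_m$ of quotients of $\Gamma$, all having the same labelled ball of radius $r$;
\item matrices $F_s\in\mathbb M_d(\mathbb Q(i)[\Lambda])$, $s\in S\cup\{1\}$, supported on elements whose coordinates lie in this ball, with $F_1\neq0$ and $\big|\|F_s\|_2-\|F_1\|_2\big|\leq\delta\|F_1\|_2$.
\end{itemize}
We take $\mathcal V$ to be the set of all quotients of $\Gamma$ in $\X_m$ with the given ball, so there are countably many such data. The matrices $F_s$ and their norms make sense for every $G\in\mathcal V$.

The associated \emph{family} $\mathcal E$ consists of the framed modules $\sH$ of type $(d,C)$, over groups in $\mathcal V$, such that
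\begin{equation}\label{family}
\St(\sH)=0\qquad\text{and}\qquad\|\varphi(s)-F_s\|_2\leq\delta\|F_1\|_2\quad\text{for all }s\in S\cup\{1\}.
\end{equation}
This family is closed under limits. For the inequalities this is Fatou's lemma. For the first condition it is Lemma \ref{lift}, with $A=\Gamma$ acting through $U$ and with $B,B_n$ trivial. Hence the set $\mathcal B(\mathcal E)$ of groups carrying a module in $\mathcal E$ is closed.

\begin{lem}\label{common}
If $\delta$ is small enough, then any $3m+5$ modules in $\mathcal E$ over the same group $G$ contain copies of a common non-zero finite $(G,\Lambda)$-module.
\end{lem}

\begin{proof}
Denote the modules by $\sH^0,\dots,\sH^{3m+4}$, with associated maps $V_j$ and $\varphi_j$. Put $t_0=\|F_1\|_2^2$. All implied constants below are absolute.

Consider $T_j=V_jV_0^*$ in the Hilbert space of $\Lambda$-equivariant operators $\sH^0\to\sH^j$ that are square integrable for $\Tr_G$. The group $G$ acts on this space by conjugation. For $s\in S\cup\{1\}$,
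$$\la sT_js^{-1},T_j\ra=\Tr(\varphi_j(s)\varphi_0(s)^*)=t_0(1+O(\delta)).$$
So there is a $G$-invariant $\widetilde T_j$ with $\|T_j-\widetilde T_j\|_2^2=O(\delta\kappa^{-2})t_0$. Let $\mathcal C$ be the commutant of both actions on $\sH^0$. The right support $y_j$ of $\widetilde T_j$ lies in $\mathcal C$. Its range is spanned by finite submodules, and it embeds in $\sH^j$ by polar decomposition. Let $z_j$ be the central support of $y_j$ in $\mathcal C$.

Define a positive functional on $\mathcal C$ by $\psi(z)=\Tr(\varphi_0(1)V_0^*zV_0)$. Then $\psi(1)\geq(1-\delta)^2t_0$. On the other hand,
$$\Tr\big(\varphi_j(1)V_0^*(1-z_j)V_0\big)=\|T_j(1-z_j)\|_2^2\leq\|T_j-\widetilde T_j\|_2^2.$$
Replacing $\varphi_j(1)$ by $\varphi_0(1)$ changes the left side by at most $\|\varphi_j(1)-\varphi_0(1)\|_2\|\varphi_0(1)\|_2=O(\delta)t_0$. Thus $\psi(1-z_j)=O(\delta(1+\kappa^{-2}))t_0$.

For small $\delta$ it follows that $z=\prod_jz_j\neq0$. By comparison of projections, we can pass successively to non-zero subprojections of $z$ that are equivalent to subprojections of $y_1,y_2,\dots$. We can take the first of these to have finite trace. The last one gives the required module.
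\end{proof}

\subsection{Non-standard embeddings do not persist}

\begin{thm}\label{meager}
For every family $\mathcal E$, the set $\mathcal B(\mathcal E)$ is nowhere dense in $\X_m$.
\end{thm}

\begin{proof}
Suppose that the closed set $\mathcal B(\mathcal E)$ contains a non-empty open set $\mathcal O\subseteq\X_m$. Choose a group in $\mathcal O\cap\mathcal H_m$ and apply Lemma \ref{enlarge} with $K=\{1\}$ and $Q=P$. The resulting groups lie in $\X_m$ by Lemma \ref{fill}. So we obtain $G\in\mathcal O$ with $(G,P)$ admissible. As a quotient of $\Gamma$, the group $G$ has property (T).

Take $a_s,b\in G$ from Lemma \ref{slots}. Let $\mathcal K$ be the list of the $3m+4$ subgroups $\la P,c\ra\cong P*\mathbb Z$ appearing in part 2 of that lemma. We choose $3m+5$ sequences of quotients $G_n\to G$.
\begin{enumerate}
\item[(i)] One sequence comes from Lemma \ref{fill}, so that the image of $P$ in $G_n$ is finite.
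\item[(ii)] For each $K\in\mathcal K$, one sequence comes from Lemma \ref{enlarge} with $Q=K\times\mathbb Z$. Since $Q$ is residually finite, these groups lie in $\X_m$ by Lemma \ref{fill}.
\end{enumerate}
Each sequence is eventually in $\mathcal O$. Along each one, choose modules $\sH_n\in\mathcal E$ over $G_n$ and take their limit. The limits belong to $\mathcal E$. By Lemma \ref{common}, a non-zero finite $(G,\Lambda)$-module $\sY$ embeds in all of them. It is coarse, and $\St(\sY)=0$. By Proposition \ref{locate},
\begin{equation}\label{dec}
\sY=\bigoplus_{x\in P\backslash G}\sL x,\qquad\text{where }\sL=\Fin_\sY(P,P)\text{ and }0<\dim_P\sL<\infty.
\end{equation}

\begin{claim}\label{c1}
$\Fin_\sY(G,P)=0$.
\end{claim}

\noindent\emph{Proof of Claim \ref{c1}.} Use the sequence (i). Apply Lemma \ref{lift} with $A=G$, $B=P$, and $B_n$ the image of $P$. Since $B_n$ is finite and $G_n$ is infinite, $\Fin_{\sH_n}(G_n,B_n)=0$ by \eqref{coarse}. \hfill$\blacksquare$

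\begin{claim}\label{c2}
If $K\in\mathcal K$ and $g\in K$, then $g\sL\subseteq\sL K$.
\end{claim}

\noindent\emph{Proof of Claim \ref{c2}.} Use the sequence (ii) for $K$. The subgroup $Q=K\times\mathbb Z$ is almost malnormal in $G_n$. Put
$$\sQ_n=\Fin_{\sH_n}(G_n,G_n)\cap\Fin_{\sH_n}(P,Q).$$
The projection onto a $(G_n,\Lambda_n)$-submodule commutes with the projection onto $\Fin_{\sH_n}(P,Q)$. So $\sQ_n$ is the closed span of the spaces $\Fin_\sZ(P,Q)$, where $\sZ$ runs over the finite submodules of $\sH_n$. Both $P$ and $K$ commute with the central subgroup $\mathbb Z\leq Q$. Hence Lemma \ref{mal} gives
$$\Fin_\sZ(P,Q)=\Fin_\sZ(\mathbb Z,Q)=\Fin_\sZ(K,Q).$$
Thus $\sQ_n$ is invariant under the left action of $K$. By the same lemma, $\sQ_n\perp\sQ_nx$ for $x\in G_n\setminus Q$.

Apply Lemma \ref{lift} twice, with $(A,B,B_n)=(G,G,G_n)$ and with $(A,B,B_n)=(P,P,Q)$. As the two projections commute, we get $\sL\subseteq\prod_\omega\sQ_n$. Let $g\in K$ and $x\in G\setminus K$. Then $g\sL\subseteq\prod_\omega\sQ_n$, while the image of $x$ lies outside $Q$ for large $n$. Therefore $g\sL\perp\sL x$. The claim follows from \eqref{dec}. \hfill$\blacksquare$

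\medskip
Let $\mathcal F=\{a_s^{\pm1}\mid s\in S\cup\{1\}\}$, a symmetric generating set of $G$. For $a\in\mathcal F$ put
$$\sN^a=\{\eta\in\sL\mid a\eta\in\sL\},\qquad\sK^a=\{\eta\in\sL\mid a\eta\in\sL a\}.$$

\begin{claim}\label{c3}
The spaces $\sN^a$ and $\sK^a$ do not depend on $a\in\mathcal F$, and $\sL=\sN^a\oplus\bigoplus_{p\in P}\sK^ap$.
\end{claim}

\noindent\emph{Proof of Claim \ref{c3}.} Put $K_b=\la P,b\ra$. Choose a transversal $T$ for $P\backslash K_b$ containing $1$ and all the elements of $bP$. By Claim \ref{c2}, for $\xi\in\sL$ we can write
$$b\xi=\sum_{\beta\in T}\xi_\beta\,\beta,\qquad\xi_\beta\in\sL.$$
Let $\sN$ be the closed span of all the vectors $\xi_1$. Let $\sK$ be the closed span of all the vectors $\xi_\beta$ with $\beta\in bP$. These two spaces are defined without reference to $a$.

Fix $a\in\mathcal F$, and put $K_a=\la P,a\ra$ and $K_{ab}=\la P,ab\ra$. Both groups belong to $\mathcal K$. We work in the free product $P*\la a\ra*\la b\ra$. The sets $K_a\beta$, $\beta\in T$, are pairwise disjoint, because $K_a\cap K_b=P$.

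In the normal form of an element of $K_aK_b$, all letters $a^{\pm1}$ precede all letters $b^{\pm1}$. In the normal form of an element of $K_{ab}$, these letters come in blocks $ab$ and $b^{-1}a^{-1}$. So $K_aK_b\cap K_{ab}=P\cup PabP$. It follows that, for $\beta\in T$,
\begin{equation}\label{cosets}
K_a\beta\cap K_{ab}=\begin{cases}P&\text{if }\beta=1,\\ Pa\beta&\text{if }\beta\in bP,\\ \emptyset&\text{otherwise.}\end{cases}
\end{equation}

By Claim \ref{c2}, the vector $ab\xi=\sum_\beta(a\xi_\beta)\beta$ lies in $\sL K_{ab}$, and its $\beta$-th term lies in $\sL K_a\beta$. By \eqref{dec} and \eqref{cosets} we conclude that $\xi_1\in\sN^a$, that $\xi_\beta\in\sK^a$ for $\beta\in bP$, and that all other $\xi_\beta$ vanish. Thus $\sN\subseteq\sN^a$ and $\sK\subseteq\sK^a$.

Moreover, $\sY=b\sY=(b\sL)G$ is spanned by $\sN G$ and $\sK G$. The space $\sN$ is right $P$-invariant. Projecting onto $\sL$, we see that $\sL$ is spanned by $\sN$ and the spaces $\sK p$, $p\in P$.

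Finally, $a$ maps $\sN^a$ into $\sL$ and maps $\sK^ap$ into $\sL ap$. The cosets $P$ and $Pap$, $p\in P$, are distinct. Hence $\sN^a$ and the spaces $\sK^ap$ are mutually orthogonal. Their subspaces $\sN$ and $\sK p$ already span $\sL$, so $\sN=\sN^a$ and $\sK=\sK^a$. \hfill$\blacksquare$

\medskip
The definitions give $a\sN^a=\sN^{a^{-1}}$ and $a\sK^aa^{-1}=\sK^{a^{-1}}$. Since $\mathcal F$ generates $G$, Claim \ref{c3} shows that $\sN$ is left $G$-invariant and that $\sK$ is invariant under all $U_g$. As $\sN\subseteq\sL$ is right invariant under $P\times H$, Claim \ref{c1} forces $\sN=0$. So $\sL=\bigoplus_{p\in P}\sK p$. The space $\sK$ is right $H$-invariant, and \eqref{transfer} gives $\dim_{\{1\}}\sK=\dim_P\sL$, which is positive and finite. Thus $\St(\sY)\neq0$, a contradiction.
\end{proof}

Let $\mathcal Y$ be the set of groups in $\X_m$ which have the properties in Proposition \ref{generic} and lie in none of the sets $\mathcal B(\mathcal E)$. Here $\Gamma$, $k$ and $\mathcal E$ run over their countably many possible values. By Theorem \ref{meager}, $\mathcal Y$ is comeager. Its members are infinite and simple, hence ICC.

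\begin{thm}\label{classification}
Let $G\in\mathcal Y$, $k\geq0$, $H=G^k$ and $\Lambda=G\times H$. Let $\Theta:\L(G)\to p\mathbb M_d(\L(\Lambda))p$ be a unital $*$-homomorphism, and put $t=\Tr(p)>0$. Assume that the columns $\xi_j$ of $p$, viewed in the module $\sY=p\,\ell^2(\Lambda)^d$, satisfy \eqref{F2} for some $C$. Then there is a right $\L(H)$-module $\sK$ of dimension $t$, with a commuting unitary representation $w$ of $G$, such that
$$\sY\cong\ell^2(G)\otimes\sK,\qquad\text{with $\Theta(u_g)$ acting as }u_g\otimes w_g.$$
\end{thm}

\begin{proof}
Let $\sZ\subseteq\sY$ be a non-zero submodule. Frame it by the projections of the $\xi_j$ onto $\sZ$. For this frame $V$ is a co-isometry, so $\|\varphi(s)\|_2^2=\dim_G\sZ$ for all $s\in S\cup\{1\}$. If $\St(\sZ)=0$, then approximating the $\varphi(s)$ by finitely supported matrices puts $\sZ$ in one of the families $\mathcal E$. This is excluded because $G\in\mathcal Y$. So $\St(\sZ)\neq0$.

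Put $\sK=\St(\sY)$. The space $\sK G$ is a submodule whose complement has zero standard part. Hence $\sK G=\sY$.

Next we show that $\sK\perp\sK x$ for $x\neq1$. Let $e\in\End_{\{1\}}(\sY)$ be a finite trace projection commuting with all $U_g$. We have $U_gR_xU_g^*=R_{gxg^{-1}}$. Hence $e^G\in L^1(\End_G(\sY))$ commutes with the $U_g$ and with the right action. Put $q=1_{[0,c]}(e^G)$ and $e_c=qeq$. The function
$$x\mapsto\Tr_{\{1\}}(e_cR_xe_cR_x^*)$$
is non-negative and conjugation invariant, and its sum is at most $c\Tr_{\{1\}}(e)$. As $G$ is ICC, it vanishes for $x\neq1$. Letting $c\to\infty$ gives $eR_xe=0$. The projections $e$ form a directed family with supremum the projection onto $\sK$, so $\sK\perp\sK x$.

Therefore $\delta_x\otimes\eta\mapsto\eta x$ is a unitary from $\ell^2(G)\otimes\sK$ onto $\sY$. Since $g(\eta x)=(U_g\eta)gx$, we may take $w_g=U_g|_\sK$. By \eqref{transfer}, $\sK$ has dimension $t$.
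\end{proof}

\section{Jones index set and crossed product decompositions}

Throughout this section $G\in\mathcal Y$ and $\M=\L(G)$, with trace $\tau$.

\begin{proof}[Proof of Theorem \ref{A}]
Write $\M^t=p\mathbb M_d(\M)p$. For a column $\xi_j$ of $p$ and $x\in\M$ we have
$$\|\Theta(x)\xi_j\|^2\leq\Tr(\Theta(x^*x))=t\|x\|_2^2.$$
So Theorem \ref{classification} applies with $k=0$. Here $\sK$ is a Hilbert space of dimension $t$, and hence $t\in\mathbb N$. Finitely generated linear groups are residually finite, while $G$ is infinite and simple. So the representation $w$ is trivial, and $\Theta$ is unitarily conjugate to $x\mapsto x\otimes1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Theorem \ref{A}, every $\M$-bimodule of finite right dimension is a multiple of $L^2(\M)$. Decompose the $\M$-$\N$-bimodule $L^2(\M)$ as $\bigoplus_iX_i^{\oplus n_i}$, with the $X_i$ irreducible and pairwise non-isomorphic.

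Each $X_i\otimes_\N\overline{X_j}$ is non-zero, so it is a non-zero multiple of $L^2(\M)$. By Frobenius reciprocity the multiplicity is $\delta_{ij}$. Hence there is a single $X_i$, and it has index one. It follows that $\N'\cap\M\cong\mathbb M_n(\mathbb C)$, and that $\N q=q\M q$ for a minimal projection $q\in\N'\cap\M$. Therefore $\M=\N\otimes(\N'\cap\M)$ and $[\M:\N]=n^2$. Every $n$ occurs, since $\M\cong\M^{1/n}\otimes\mathbb M_n(\mathbb C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Write $\M=\mathcal B\rtimes D$, with canonical unitaries $(v_h)_{h\in D}$. Consider the dual coaction
$$\Delta:\M\to\M\vt\M,\qquad\Delta(bv_h)=bv_h\otimes v_h\quad(b\in\mathcal B,\ h\in D).$$
It satisfies $(\tau\otimes\id)\Delta(x)=\tau(x)1$. So the vectors $\Delta(u_g)(1\otimes u_y)$, $g,y\in G$, are orthonormal. Theorem \ref{classification} therefore applies with $k=d=1$ and $p=1$. We obtain a homomorphism $w:G\to\sU(\M)$ and a unitary $W\in\M\vt\M$ with
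\begin{equation}\label{coaction}
W^*\Delta(u_g)W=u_g\otimes w_g\qquad(g\in G).
\end{equation}

Since $(\Delta\otimes\id)\Delta=(\id\otimes\Delta)\Delta$, the representations $u_g\otimes w_g\otimes w_g$ and $u_g\otimes\Delta(w_g)$ are conjugate by a unitary $\sum_xu_x\otimes z_x$, with $z_x\in\M\vt\M$. The function $x\mapsto\|z_x\|_2$ is square summable and conjugation invariant, so it is supported at $1$. Thus $w_g\otimes w_g$ is conjugate to $\Delta(w_g)$. Taking traces gives $\tau(w_g)^2=\tau(w_g)$. As $G$ is simple, either $w$ is trivial or $\tau(w_g)=0$ for all $g\neq1$.

Suppose that $w$ is trivial. Then $W^*(v_h\otimes v_h)W\in\M\otimes1$ for all $h\in D$. If $D$ were infinite, then $v_h\to0$ weakly as $h\to\infty$. The conditional expectations of these unitaries onto $\M\otimes1$ would then tend to $0$ in $\|\cdot\|_2$, which is absurd. So $D$ is finite.

Suppose instead that the $w_g$ are orthonormal. The action of $D$ on the center of $\mathcal B$ is ergodic and trace preserving, so $\mathcal B$ is either finite dimensional or diffuse. Assume it is diffuse, and take unitaries $b_n\in\mathcal B$ tending weakly to $0$. By \eqref{coaction},
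$$W^*(b_n\otimes1)W=\sum_{g\in G}\tau(b_nu_g^*)\,u_g\otimes w_g.$$
Approximate $W$ by a finite sum of elementary tensors. This gives a finite rank projection $e$ on $L^2(\M)$ such that
$$\|(1\otimes e)(W^*(b_n\otimes1)W)\|_2\geq\tfrac12\quad\text{for all }n.$$
The square of this norm equals $\sum_g|\tau(b_nu_g^*)|^2\|ew_g\|_2^2$. It tends to $0$ by dominated convergence, because $\sum_g\|ew_g\|_2^2<\infty$. This contradiction shows that $\mathcal B$ is finite dimensional.
\end{proof}

\appendix
\section{Enlarging a peripheral subgroup}

\begin{proof}[Proof of Lemma \ref{slots}]
By (R2), choose a loxodromic $h$ with $E(h)=\la h\ra$. Then $G$ is hyperbolic relative to $\{P,\la h\ra\}$. Choose $x\in G$ with $xs\notin\la h\ra$ for all $s\in S\cup\{1\}$. Let $X$ be a finite symmetric generating set containing these elements $xs$. Let $\mathcal C$ be the Cayley graph of $G$ with respect to $X\sqcup P\sqcup\la h\ra$.

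The subgroup $\la h\ra$ is hyperbolically embedded in $(G,X\cup P)$ \cite[Remark 4.26]{DGO17}. Let $\hat d$ be the corresponding proper metric on $\la h\ra$. A \emph{component} of a path is a maximal subpath labelled in $\la h\ra$. Two components are \emph{connected} if they lie in the same left coset of $\la h\ra$.

By \cite[Proposition 4.14 and Lemma 4.21]{DGO17}, there is a constant $D>0$ with the properties below. Call a word \emph{good} if it alternates between letters of $(X\cup P)\setminus\la h\ra$ and letters $h^j$ with $\hat d(1,h^j)>50D$.
\begin{enumerate}
\item[(a)] In a geodesic quadrilateral, a side which is a component connected to no other component has $\hat d$-length at most $4D$.
\item[(b)] Paths labelled by good words are $(4,1)$-quasi-geodesics in $\mathcal C$.
\item[(c)] Take two paths labelled by good words, whose initial points and terminal points are at bounded distance. If they are long enough, then five consecutive components of one are connected to five consecutive components of the other, in order.
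\end{enumerate}

Choose $N$ such that $\hat d(1,h^j)>50D$ whenever $|j|\geq N$. Put $n_i=3^iN$ and
$$a_s=h^{n_1}x\,h^{n_2}(xs)\,h^{n_3},\qquad b=h^{n_4}x\,h^{n_5}x\,h^{n_6}.$$
Since $a_1^{-1}a_s=h^{-n_3}sh^{n_3}$, the elements $a_s$ generate $G$. Fix $s$, and put $a=a_s$ and $K=\la P,a,b\ra$.

Take a normal form in the abstract free product $P*\la a\ra*\la b\ra$. Substitute the above words and merge adjacent powers of $h$. The exponents that occur are $\pm n_i$, or $\pm n_i\pm n_j$ with $i\neq j$. They are non-zero multiples of $N$, so the resulting word is good. The merged exponents are even multiples of $N$. Hence $\pm n_2$ and $\pm n_5$ occur only as the middle exponents of $a^{\pm1}$ and $b^{\pm1}$, respectively.

By (b), $K=P*\la a\ra*\la b\ra$, and each element of $K$ not conjugate into $P$ within $K$ acts loxodromically on $\mathcal C$. The vertices of the corresponding paths stay at bounded word distance from $K$. By \cite[Proposition 3.15]{Os06a}, so do the vertices of geodesics with the same endpoints. Thus $K$ is quasiconvex relative to $\{P,\la h\ra\}$.

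We check that $\{K,\la h\ra\}$ is almost malnormal. Conjugates of $\la h\ra$ have bounded orbits on $\mathcal C$ and meet conjugates of $P$ trivially. So they meet $K$ trivially. Now suppose that $I=K\cap gKg^{-1}$ is infinite.

Assume first that $I$ contains no element acting loxodromically on $\mathcal C$. Then all elements of $I$ and of $g^{-1}Ig$ are conjugate into $P$ within the free product $K$. Hence each of these two subgroups is conjugate into $P$ within $K$. The almost malnormality of $P$ gives $g\in K$.

Otherwise, take a loxodromic $w\in I$. Apply (c) to the good paths from $1$ to $w^j$ and from $g$ to $w^jg=g(g^{-1}wg)^j$, for large $j$. We find consecutive components $u_0,u_1,u_2$ of the first path connected to consecutive components $v_0,v_1,v_2$ of the second, where $u_1$ is the middle component of a letter $c\in\{a^{\pm1},b^{\pm1}\}$.

By (a), the two $\la h\ra$-edges joining corresponding endpoints of $u_1$ and $v_1$ have $\hat d$-length at most $4D$. So the exponents of $u_1$ and $v_1$ differ by a multiple of $N$ of $\hat d$-length at most $8D$, and are therefore equal. Thus $v_1$ is also the middle component of a letter $c$. In particular, $u_1$ and $v_1$ are preceded by the same letter $y\notin\la h\ra$.

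The element joining the initial vertices of $u_1$ and $v_1$ then lies in $\la h\ra\cap y^{-1}\la h\ra y=\{1\}$. So these vertices coincide. Let $z$ be the prefix of $c$ preceding its middle component. The common vertex lies in both $Kz$ and $gKz$, whence $g\in K$.

By \cite[Theorem 1.1]{Ya14}, a relatively hyperbolic group remains so when its peripheral subgroups are enlarged to an almost malnormal family of relatively quasiconvex subgroups. Hence $G$ is hyperbolic relative to $\{K,\la h\ra\}$, and therefore relative to $K$ by (R1). For each $c\in\{b,a,ab,a^{-1}b\}$ we have $K\cong\la P,c\ra*\mathbb Z$. By (R1) again, $G$ is hyperbolic relative to the proper subgroup $\la P,c\ra$.
\end{proof}

\end{document}
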